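\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\VP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Local minima of the volume product\\ that are not polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the positive semidefinite $r\times r$ matrices of trace one, $r\ge3$, form a strict local minimizer of the volume product in the Banach--Mazur space of convex bodies. More generally, the base of a symmetric cone is a local minimizer exactly when the cone has no Lorentz factor. Hence in every dimension $n\ge5$ there are strict local minimizers that are neither polytopes nor global minimizers, and their volume product can exceed that of the simplex by a factor exponential in $n$. Among symmetric bodies, the unit balls of the operator norm and of the trace norm on real $m\times m$ matrices, $m\ge3$, are strict local minimizers. The proofs rest on a coupling of the cone measures of a body and of its polar.
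\end{abstract}

\section{Introduction and Preliminaries}

Let $K$ be a convex body in $\R^n$, $n\ge2$, and let $|K|$ be its volume. When $0$ is an interior point of $K$, its \emph{polar} is $K^\circ=\{y:\ip xy\le1\text{ for all }x\in K\}$. The \emph{volume product}
$$
\VP(K)=\min_{z\in\operatorname{int}K}|K|\,|(K-z)^\circ|
$$
is an affine invariant. The minimum is attained at the \emph{Santal\'o point}, which is the origin exactly when $K^\circ$ has centroid $0$. The \emph{Banach--Mazur distance} $d_{BM}(K,L)$ is the infimum of the numbers $\lambda\ge1$ such that $L'\subset K'\subset\lambda L'$ for some nonsingular affine images $K'$, $L'$ of $K$, $L$. Local minimizers, and strict local minimizers, are understood in the space of affine classes with this distance.

Mahler's problem asks whether $\VP$ is smallest for the simplex $\Delta_n$ and, among symmetric bodies, for the cube and the other Hanner polytopes. Mahler \cite{Ma} settled the planar case. Dimension three is due to Iriyeh and Shibata \cite{IS} for symmetric bodies and to Chen, Li, Xi and Xu \cite{CLXX} in general. Proofs in all dimensions were recently released by OpenAI \cite{O1,O2}; they are not used here. For further history see \cite{FMZ}.

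The local form of the problem has been studied from two sides. On one side, Nazarov, Petrov, Ryabogin and Zvavitch \cite{NPRZ} showed that the cube is a strict local minimizer among symmetric bodies, Kim \cite{Kim} did the same for all Hanner polytopes, and Kim and Reisner obtained the following.

\medskip
\noindent\textbf{Theorem} \cite{KR}. {\it If $d_{BM}(K,\Delta_n)=1+\delta$ and $\delta<\delta(n)$, then $\VP(K)\ge\VP(\Delta_n)+c(n)\delta$, where $\delta(n),c(n)>0$.}
\medskip

On the other side there are necessary conditions. Reisner, Sch\"utt and Werner \cite{RSW} proved that the Gauss curvature of a local minimizer vanishes wherever it is defined (see also \cite{GM,HHL}), and this has been read as an indication that minimizers are polytopes. In the plane, parallelograms are the only local minimizers among symmetric bodies \cite{BMMR,HHL}. Guberman \cite{Gu} found combinatorial restrictions on polytopal local minimizers. Klartag \cite{Kl} derived from projective perturbations an inequality between the covariance matrices of a local minimizer and of its polar, and showed that bases of homogeneous cones, the ball among them, satisfy it with equality. For the opposite problem the local and global answers coincide: ellipsoids are the only local maximizers \cite{MR}.

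As far as we know, simplices and Hanner polytopes have been the only known local minimizers, and two questions have remained open. Must a local minimizer be a global one? Must it at least be a polytope? We answer both in the negative, for general bodies and for symmetric bodies.

Recall from \cite{FK} that the symmetric (homogeneous and self-dual) cones are the cones of squares $J_+$ of Euclidean Jordan algebras $J$. Such an algebra is a direct sum of simple ideals, and the simple algebras are
\begin{itemize}
\item $\R$, of rank $1$;
\item the \emph{spin factors}, of rank $2$, whose cones are the Lorentz cones of dimension at least $3$;
\item the Hermitian $r\times r$ matrices over $\R$, $\C$ or $\mathbb H$, of rank $r\ge3$, and the Hermitian $3\times3$ matrices over the octonions.
\end{itemize}
All compact bases of $J_+$ are affinely equivalent, and we denote any of them by $S(J)$. Thus $S(\R^{n+1})$ is the simplex, and for the algebra $\Sym_r$ of real symmetric matrices, $S(\Sym_r)$ is the set of positive semidefinite matrices of trace one.

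\begin{theorem}\label{th:jordan}
Let $J$ be a Euclidean Jordan algebra of dimension $n+1\ge3$. Then $S(J)$ is a local minimizer of the volume product if and only if no simple ideal of $J$ is a spin factor. In that case there are $\delta_0,c>0$ such that every convex body $K$ with $d_{BM}(K,S(J))=1+\delta<1+\delta_0$ satisfies
$$
\VP(K)\ge\VP(S(J))+c\,\delta^{1+d/2},
$$
where $d$ is the dimension of the set of extreme points of $S(J)$.
\end{theorem}

For $J=\R^{n+1}$ we have $d=0$, and we recover the theorem of Kim and Reisner. The smallest new example is the five-dimensional body $S(\Sym_3)$. The summands that must be excluded are those of rank two, as in Gleason's theorem \cite{Gl}.

\begin{corollary}\label{cor}
For every $n\ge5$ and every integer $1\le k\le(n+1)/6$ there is a strict local minimizer $K\subset\R^n$ that is not a polytope and satisfies $\VP(K)=(\pi^4/32)^k\,\VP(\Delta_n)$. For $n\ge5$ there are at least $\exp(cn^{1/3})$ affinely inequivalent strict local minimizers in $\R^n$, with an absolute constant $c>0$.
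\end{corollary}

Note that $\pi^4/32>3$. For the symmetric problem, let $B_m$ be the unit ball of the operator norm on the real $m\times m$ matrices.

\begin{theorem}\label{th:operator}
Let $B=B_{m_1}\times\dots\times B_{m_k}$ have dimension at least $2$. Then $B$ is a local minimizer of the volume product among symmetric convex bodies if and only if no $m_i$ equals $2$. In that case there are $\delta_0,c>0$ such that every symmetric convex body $K$ with $d_{BM}(K,B)=1+\delta<1+\delta_0$ satisfies $\VP(K)\ge\VP(B)+c\,\delta^{1+d/2}$, where $d$ is the larger of the dimensions of the sets of extreme points of $B$ and $B^\circ$.
\end{theorem}

When all $m_i$ equal $1$ this gives the theorem of \cite{NPRZ}. By polarity the trace norm ball $B_m^\circ$, $m\ge3$, is a strict local minimizer too. The bodies $B_3\times[-1,1]^{n-9}$ are non-polytopal examples in every dimension $n\ge9$.

The proofs in \cite{NPRZ,KR} attach a point to each of finitely many faces and discard errors of order $\delta^2$. Our bodies have curved families of faces. A perturbation of size $\delta$ can then turn normals by $\sqrt\delta$, so the quadratic terms are as large as the main term. We start instead from an inequality (Lemma~\ref{lem:main}) that bounds the change of $\log(|K||K^\circ|)$ from below by a nonnegative term plus a correlation between the displacements of the normals of $K$ and of $K^\circ$. Section~2 bounds these displacements in $L^2$. Section~3 shows that the correlation is negligible when a certain Radon-type operator is compact, and deduces a general criterion for local minimality (Proposition~\ref{prop:criterion}). Sections~4 and~5 verify the criterion.

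We write $\ext K$ for the set of extreme points, $\|\cdot\|_K$ for the gauge of $K$ (which need not be even), and $h_K=\|\cdot\|_{K^\circ}$ for the support function. The gradient $\nu_K(z)$ of the gauge exists almost everywhere and is homogeneous of degree zero. It is an exposed point of $K^\circ$, and $\ip{\nu_K(z)}z=\|z\|_K$. The \emph{cone measure} $\mu_K$ is the law of $Z/\|Z\|_K$ for $Z$ uniform in $K$. At a boundary point with outer unit normal $\theta$, its density with respect to surface area is $h_K(\theta)/(n|K|)$, and $\nu_K=\theta/h_K(\theta)$. Hence
\begin{equation}\label{eq:cone}
|L|=|K|\int\|z\|_L^{-n}\,d\mu_K(z),\qquad
V_1(K,L)=|K|\int h_L(\nu_K(z))\,d\mu_K(z),
\end{equation}
where $V_1(K,L)$ is the mixed volume of $K,\dots,K,L$. Standard facts on mixed volumes are taken from \cite{Sch}. The positive constants $C,c$ may change from line to line. They depend on the reference body $B$ but never on its perturbation $K$.

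\section{Stability of the normals}

In this section and the next we fix a convex body $B\subset\R^n$ and a closed group $G\subset O(n)$ that preserves $B$. We assume that $B$ and $B^\circ$ have centroid $0$, so that $\VP(B)=|B||B^\circ|$, and that $\ext B$ and $\ext B^\circ$ are finite unions of $G$-orbits. Let $X$ and $Y$ be random points with laws $\mu_B$ and $\mu_{B^\circ}$, and put
$$
U=\nu_B(X)\in\ext B^\circ,\qquad V=\nu_{B^\circ}(Y)\in\ext B.
$$
The joint law of $X$ and $Y$ will be chosen in Section~3.

Every orbit in $\ext B^\circ$ has positive probability for $U$. Indeed, $\|z\|_B$ is the maximum of $\ip uz$ over $u$ in the support of $U$ for almost every $z$, hence for every $z$. So this support has convex hull $B^\circ$ and contains $\ext B^\circ$, and the orbits are finitely many disjoint compact sets. The same holds for $V$.

Let $K$ be a convex body with $\frac12B\subset K\subset2B$, and set
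$$
\rho(K)=|K\triangle B|+|K^\circ\triangle B^\circ|,\qquad
\xi=\nu_{K^\circ}(Y)-V,\qquad \eta=\nu_K(X)-U.
$$
If $L$ is another such body, polar coordinates give
\begin{equation}\label{eq:symdiff}
c\,|K\triangle L|\le\E\big|\|X\|_K-\|X\|_L\big|\le C\,|K\triangle L|.
\end{equation}

That the displacement of the Santal\'o point costs only a term of second order is an idea of \cite[Section 2]{KR}. We need it with $\rho$ in place of the Hausdorff distance.

\begin{lemma}\label{lem:santalo}
$|K||K^\circ|\le\VP(K)+C\rho(K)^2$.
\end{lemma}

\begin{proof}
For $z\in\operatorname{int}K$ and $y\in K^\circ$, the number $t=\ip zy$ lies in $[-C,1)$, where $(1-t)^{-n-1}\ge1+(n+1)t+ct^2$. Also $|\int_{K^\circ}y\,dy|\le C\rho(K)$. Therefore
$$
|(K-z)^\circ|=\int_{K^\circ}\frac{dy}{(1-\ip zy)^{n+1}}
\ge|K^\circ|-C\rho(K)|z|+c|z|^2\ge|K^\circ|-C\rho(K)^2.
$$
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $dg$ be the Haar probability measure of $G$. For all $z\in B$ and $z'\in B^\circ$,
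$$
\int_G\|gz\|_K\,dg\le1+C\rho(K),\qquad\int_G\|gz'\|_{K^\circ}\,dg\le1+C\rho(K).
$$
\end{lemma}

\begin{proof}
By duality it is enough to prove the second inequality. We first bound the volume of $M=\conv(K\cup B)$; estimates of this kind are used in the stability theory of the Brunn--Minkowski inequality \cite{FvHT}. Put $N=K\cap B$. Since $h_M+h_N\le h_K+h_B$, monotonicity of mixed volumes gives
$$
V_1(N,M)\le V_1(N,K)+V_1(N,B)-|N|\le|K|+|B|-|N|=|N|+|K\triangle B|.
$$
Minkowski's inequality $|N|^{n-1}|M|\le V_1(N,M)^n$ now yields $|M|\le|B|+C\rho(K)$. By (\ref{eq:cone}),
$$
\E\big(\|U\|_{K^\circ}-1\big)_+=\E\,h_M(U)-1=\frac{V_1(B,M)}{|B|}-1\le\frac{|M|}{|B|}-1\le C\rho(K).
$$
The convex function $z'\mapsto\int_G\|gz'\|_{K^\circ}\,dg$ attains its maximum on $B^\circ$ at an extreme point $u$. Its value there is the expectation of $\|U\|_{K^\circ}$ conditioned on the event $U\in Gu$, whose probability is at least $c$.
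\end{proof}

\begin{proposition}\label{prop:energy}
$\E|\xi|^2+\E|\eta|^2\le C\rho(K)$.
\end{proposition}

\begin{proof}
By duality we need only treat $\eta$. Put $w=\|\cdot\|_K-\|\cdot\|_B$, so that $\eta=\nabla w(X)$. With $\nabla_S$ denoting the spherical gradient,
$$
\E|\eta|^2\le C\int_{S^{n-1}}\big(w^2+|\nabla_Sw|^2\big),
$$
and $\int_{S^{n-1}}w^2\le C\rho(K)$ by (\ref{eq:symdiff}).

Let $\Pi$ be a two-dimensional subspace, and let $A$ and $D$ be the orthogonal projections of $K^\circ$ and $B^\circ$ on $\Pi$. On $\Pi$ we have $h_A=\|\cdot\|_K$ and $w=h_A-h_D$. We integrate over the unit circle of $\Pi$, and then use (\ref{eq:cone}) in the plane together with $t^{-2}\ge3-2t$:
\begin{align}
\frac12\int_0^{2\pi}(w'^2-w^2)&=2V_1(D,A)-|A|-|D|\notag\\
&\le2|D|\int\big(\|\nu_D(z)\|_K+\|z\|_A-2\big)\,d\mu_D(z).\label{eq:plane}
\end{align}
Here $\nu_D(z)\in B\cap\Pi$. Each $z\in D$ is the projection of a point $z'\in B^\circ$, which can be chosen independently of $K$, and $\|z\|_A\le\|z'\|_{K^\circ}$.

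Apply (\ref{eq:plane}) to $g^{-1}K$ in place of $K$, which replaces $w$ by $w\circ g$, and average over $g\in G$. By Lemma~\ref{lem:orbit} the right side becomes at most $C\rho(K)$. Averaging also over all $\Pi$, we get $\int|\nabla_Sw|^2\le C\int w^2+C\rho(K)\le C\rho(K)$.
\end{proof}

\section{Construction of an auxiliary coupling}

Consider the \emph{incidence set}
$$
I=\{(u,v)\in\ext B^\circ\times\ext B:\ip uv=1\}.
$$
We assume from now on:

\begin{itemize}
\item[(A)] $I$ is a finite union of $G$-orbits, and the indicator function of each orbit is the restriction to $I$ of a function on $\R^n\times\R^n$ that is affine in each variable.
\end{itemize}

For $u\in\ext B^\circ$, the fiber $I_u=\{v:(u,v)\in I\}$ is the set of extreme points of the face $F_u=\{z\in B:\ip uz=1\}$. It is a finite union of orbits of the stabilizer of $u$. Let $\sigma_u$ be the average of the invariant probability measures on these orbits. For $v\in\ext B$ define $I^v$ and $\sigma^v$ in the same way. The \emph{incidence walk} on the disjoint union of $\ext B^\circ$ and $\ext B$ moves from $u$ to a point with law $\sigma_u$, and from $v$ to a point with law $\sigma^v$. Our second assumption is:

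\begin{itemize}
\item[(B)] There is $k\ge1$ such that, from every starting point, the law of the walk after $k$ steps is absolutely continuous with respect to the invariant measures on the orbits.
\end{itemize}

A step of the walk maps invariant measures to invariant measures, so it preserves absolute continuity. Hence it suffices to check (B) for starting points in one of the two sets. Condition (B) holds for polytopes and fails for the Euclidean ball.

\begin{lemma}\label{lem:coupling}
The pair $(X,Y)$ can be given a $G$-invariant joint law with the following properties.
\begin{enumerate}
\item $W=(U,V)$ lies in $I$, and its law $\pi$ gives positive mass to each orbit.
\item $X$ and $Y$ are conditionally independent given $W$.
\item Given $X$, the law of $V$ is equivalent to $\sigma_U$ and has mean $X$. Given $Y$, the law of $U$ is equivalent to $\sigma^V$ and has mean $Y$.
\end{enumerate}
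\end{lemma}

\begin{proof}
We first show that $X$ lies almost surely in the relative interior of $F_U$. For $z\in F_u$, the function $\ip\cdot z$ attains its maximum on the manifold $Gu$ at $u$. So the tangent space of $Gu$ at $u$ is orthogonal to the linear span of $F_u$, and $\dim Gu+\dim F_u\le n-1$. Using smooth local sections of $G\to Gu$, we see that the union of the relative boundaries of the faces $gF_u$ has Hausdorff dimension at most $n-2$. It is therefore $\mu_B$-null.

The support of $\sigma_U$ has convex hull $F_U$. Hence the function
$$
\theta\mapsto\int\exp\ip\theta{v-X}\,d\sigma_U(v)
$$
is strictly convex and coercive on the linear space parallel to $F_U$. Let $\theta$ be its unique minimum point. The probability measure proportional to $\exp\ip\theta v\,d\sigma_U(v)$ has mean $X$. Given $X$, draw $V'$ from this measure. Dually, given $Y$, draw a point $U'\in I^V$ with mean $Y$.

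Both $(U,V')$ and $(U',V)$ have invariant laws on $I$. The divergence theorem gives $\E[\phi(X)U]=\frac1{n|B|}\int_B\nabla\phi$ for smooth $\phi$. As $B$ has centroid $0$, it follows that
$$
\E U=0,\qquad\E V'=\E X=0,\qquad\E[U\otimes V']=\E[U\otimes X]=\tfrac1n\Id.
$$
The same identities hold for $(U',V)$. By (A), the two laws give the same mass to each orbit, so they coincide. Call this law $\pi$. It charges every orbit of $I$, because $U$ charges every orbit of $\ext B^\circ$ and the conditional law of $V'$ is equivalent to $\sigma_U$. Finally, draw $W$ from $\pi$, and then draw $X$ and $Y$ independently from their conditional laws given $(U,V')=W$ and $(U',V)=W$, respectively.
\end{proof}

All random variables below are functions of $(X,Y)$. We write $\E_X$, $\E_Y$, $\E_W$ for the conditional expectations given $X$, $Y$, $W$.

\begin{lemma}\label{lem:main}
Put $x=\nu_{K^\circ}(Y)\in K$ and $y=\nu_K(X)\in K^\circ$. Then
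\begin{equation}\label{eq:sign}
\ip U\xi+\ip\eta V+\ip\xi\eta=\ip xy-1\le0
\end{equation}
and
\begin{equation}\label{eq:main}
\frac1n\log\frac{|K||K^\circ|}{|B||B^\circ|}\ \ge\ \E\big(1-\ip xy\big)+\E\ip\xi\eta.
\end{equation}
\end{lemma}

\begin{proof}
Since $x=V+\xi$, $y=U+\eta$ and $\ip UV=1$, we have (\ref{eq:sign}). By Lemma~\ref{lem:coupling},
\begin{equation}\label{eq:cond}
\E_X\ip\eta V=\ip\eta X=\|X\|_K-1,\qquad\E_Y\ip U\xi=\|Y\|_{K^\circ}-1.
\end{equation}
By (\ref{eq:cone}) and Jensen's inequality,
$$
\frac1n\log\frac{|K|}{|B|}\ge-\E\log\|X\|_K\ge\E(1-\|X\|_K)=-\E\ip\eta V.
$$
Add the dual inequality and use (\ref{eq:sign}).
\end{proof}

The next lemma is the only place where (B) enters.

\begin{lemma}\label{lem:compact}
The operator $(\E_X\E_Y)^{k+1}$ is compact on $L^1$, and $\E_X\E_Y$ is compact on $L^2$. The same holds with $X$ and $Y$ interchanged.
\end{lemma}

\begin{proof}
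Let $Q_X=\E_W\E_X$ and $Q_Y=\E_W\E_Y$, acting on functions of $W$. These are Markov operators on $I$ that preserve $\pi$ and commute with $G$. The transition $Q_X$ keeps $u$ and replaces $v$ by a point whose law is absolutely continuous with respect to $\sigma_u$; the transition $Q_Y$ acts in the dual way. By (B), $(Q_YQ_X)^k$ is therefore an integral operator with a $G$-invariant kernel in $L^1(\pi\otimes\pi)$.

For any invariant kernel $\kappa$, the integral of $|\kappa|$ in either variable is constant on each orbit of the other variable, so it is at most $C\|\kappa\|_{L^1(\pi\otimes\pi)}$. By Schur's test, the same quantity bounds the operator norm on $L^1(\pi)$ and on $L^2(\pi)$. Approximating by continuous invariant kernels, we find that $(Q_YQ_X)^k$ is compact on both spaces.

Conditional independence gives $\E_X\E_Y=\E_X\E_W\E_Y$ and $\E_Y\E_X=\E_Y\E_W\E_X$. Hence
$$
(\E_X\E_Y)^{k+1}=\E_X(Q_YQ_X)^k\E_W\E_Y
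$$
is compact on $L^1$ and $L^2$. For $T=\E_X\E_Y$ on $L^2$, the power $(T^*T)^{k+1}=\E_YT^{k+1}$ is compact, so $T$ is compact.
\end{proof}

Let $\HH$ be the space of continuous functions $h$ on $I$ that are \emph{separately linear}: each $h(u,\cdot)$ agrees on $I_u$ with a linear function, and each $h(\cdot,v)$ agrees on $I^v$ with a linear function. The next lemma shows that $\HH$ describes the cases of near equality in (\ref{eq:sign}).

\begin{lemma}\label{lem:limit}
The space $\HH$ is finite-dimensional. Moreover, let
$$
a_j=\ip U{\alpha_j(Y)},\qquad b_j=\ip{\beta_j(X)}V,\qquad r_j=\ip{\hat\xi_j(Y)}{\hat\eta_j(X)},
$$
where $a_j,b_j$ are bounded in $L^1$ and $\hat\xi_j,\hat\eta_j\to0$ weakly in $L^2$. Then $\E r_j\to0$. If also $a_j+b_j+r_j\to0$ in $L^1$, then along a subsequence $b_j\to h(W)$ and $a_j\to-h(W)$ in $L^1$, for some $h\in\HH$.
\end{lemma}

\begin{proof}
For each bounded function $\psi$ of $Y$, Lemma~\ref{lem:compact} gives
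\begin{equation}\label{eq:weak}
\|\E_X(r_j\psi)\|_1\le\|\hat\eta_j\|_2\,\|\E_X\E_Y(\psi\hat\xi_j)\|_2\longrightarrow0.
\end{equation}
In particular $\E r_j\to0$. Assume now that $a_j+b_j+r_j\to0$ in $L^1$.

\emph{Step 1: recovering $b_j$ from $a_j$.} Let $M=\E_X[V\otimes V]$, let $M^+$ be its pseudo-inverse, and let $\Omega_\eps$ be the event that all nonzero eigenvalues of $M$ are at least $\eps$. Define
$$
R_\eps f=1_{\Omega_\eps}\ip{M^+\E_X(fV)}V.
$$
Then $|R_\eps f|\le C\eps^{-1}\E_X|f|$. Since $V$ lies almost surely in the range of $M$, we have $R_\eps b_j=1_{\Omega_\eps}b_j$. Since $V$ is a bounded function of $Y$, (\ref{eq:weak}) gives $R_\eps r_j\to0$ in $L^1$. Thus $R_\eps(a_j+b_j)\to0$ in $L^1$.

The event $\Omega_\eps$ is $G$-invariant and depends only on $X$. So $\PP(\Omega_\eps^c\mid Y,W)=\PP(\Omega_\eps^c\mid W)$ is constant on each orbit of $I$, and is at most $C\,\PP(\Omega_\eps^c)$. As $a_j$ and $\hat\xi_j$ are functions of $(Y,W)$,
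$$
\|b_j1_{\Omega_\eps^c}\|_1\le\|a_j1_{\Omega_\eps^c}\|_1+\|\hat\eta_j\|_2\|\hat\xi_j1_{\Omega_\eps^c}\|_2+o(1)\le C'\,\PP(\Omega_\eps^c)^{1/2}+o(1),
$$
with $C'$ independent of $j$ and $\eps$. Now $b_j+R_\eps a_j=b_j1_{\Omega_\eps^c}+R_\eps(a_j+b_j)$. Denoting by $R'_\eps$ the operator obtained by interchanging $X$ and $Y$, we conclude that
\begin{equation}\label{eq:recover}
\lim_{\eps\to0}\limsup_{j}\|b_j+R_\eps a_j\|_1=0,\qquad
\lim_{\eps\to0}\limsup_{j}\|a_j+R'_\eps b_j\|_1=0.
\end{equation}

\emph{Step 2: compactness.} Fix $\tau>0$. Apply the two relations (\ref{eq:recover}) alternately, $4(k+1)$ times in all, choosing each new $\eps$ small in terms of $\tau$ and the norms of the operators already chosen. This gives
$$
\limsup_j\|b_j-T_1T_2b_j\|_1\le\tau,
$$
where each $T_i$ is a product of $k+1$ operators of the form $R_\eps R'_{\eps'}$. We have $|T_if|\le C_\tau(\E_X\E_Y)^{k+1}|f|$. By Lemma~\ref{lem:compact}, $T_i$ maps bounded subsets of $L^1$ to uniformly integrable sets, so it is weakly compact. By the Dunford--Pettis theorem, a product of two weakly compact operators on $L^1$ is compact \cite[Section VI.8]{DS}. As $\tau$ is arbitrary, $(b_j)$ is relatively compact in $L^1$. By symmetry so is $(a_j)$.

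\emph{Step 3: the limit.} Pass to a subsequence with $a_j\to a$ and $b_j\to b$. Then $r_j\to-a-b$ in $L^1$. By (\ref{eq:weak}), $a+b$ is orthogonal to all products of a bounded function of $X$ and a bounded function of $Y$, so $a+b=0$. Since $R_\eps b=1_{\Omega_\eps}b$ for all $\eps$, and likewise for $a$, the limit $b$ belongs to the space $\HH_1$ of integrable variables that can be written both as $\ip{\beta(X)}V$ and as $\ip U{\alpha(Y)}$.

It remains to identify $\HH_1$ with $\HH$. Clearly $h(W)\in\HH_1$ for $h\in\HH$. Any $f\in\HH_1$ is a function of $(X,W)$ and also of $(Y,W)$, so $f=\E[f\mid X,W]=\E_Wf$. Steps 1 and 2, applied with $b_j=-a_j\in\HH_1$ and $r_j=0$, show that the unit ball of $\HH_1$ is relatively compact. Hence $\HH_1$ is a finite-dimensional $G$-invariant subspace of $L^1(\pi)$. Convolution with a suitable continuous approximate identity on $G$ is invertible on such a subspace, so its elements have continuous representatives. If $h$ is one of them, then by part 3 of Lemma~\ref{lem:coupling}, $h(u,\cdot)$ is linear $\sigma_u$-almost everywhere for almost every $u$. By continuity it is linear on $I_u$ for every $u$. The same holds in the other variable, so $h\in\HH$.
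\end{proof}

The last hypothesis says that $\HH$ contains only the functions produced by affine changes of $B$. It has a general and a symmetric version.

\begin{itemize}
\item[(C)] Every $h\in\HH$ has the form $h(u,v)=\ip u{Av}$ with $A:\R^n\to\R^n$ affine.
\item[(C$'$)] $-\Id\in G$, and every $h\in\HH$ that is \emph{even}, that is $h(-u,-v)=h(u,v)$, has the form $\ip u{Av}$ with $A$ linear.
\end{itemize}

\begin{proposition}\label{prop:criterion}
Assume {\rm(A)}, {\rm(B)} and {\rm(C)}. There are $\delta_0,c>0$ such that every convex body at Banach--Mazur distance $1+\delta<1+\delta_0$ from $B$ has an affine image $K$ with $\frac12B\subset K\subset2B$ and
\begin{equation}\label{eq:stab}
\VP(K)\ge\VP(B)+c\rho(K),\qquad\rho(K)\ge c\,\delta^{1+d/2}.
\end{equation}
Here $d$ is the largest dimension of an orbit in $\ext B$ or $\ext B^\circ$. Under {\rm(A)}, {\rm(B)} and {\rm(C$'$)} the same holds for symmetric bodies.
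\end{proposition}

\begin{proof}
Suppose that the first inequality cannot be achieved with $c=1/j$ for a body $K_j$, where $d_{BM}(K_j,B)\to1$. Replace $K_j$ by an affine image that minimizes $|K_j\triangle B|$. For convex bodies, convergence to $B$ in the symmetric difference metric is equivalent to Hausdorff convergence. So for large $j$ the minimum is attained, and $K_j\to B$. We have $K_j\ne B$ and $\VP(K_j)<\VP(B)+\rho(K_j)/j$.

Let $\xi_j,\eta_j,x_j,y_j$ correspond to $K_j$, and put
$$
\Lambda_j=\E|\ip U{\xi_j}|+\E|\ip{\eta_j}V|.
$$
By (\ref{eq:symdiff}), its dual, and (\ref{eq:cond}), we have $0<\rho(K_j)\le C\Lambda_j$. By Proposition~\ref{prop:energy}, $\Lambda_j\to0$, and the vectors $\hat\xi_j=\xi_j/\sqrt{\Lambda_j}$ and $\hat\eta_j=\eta_j/\sqrt{\Lambda_j}$ are bounded in $L^2$.

They also tend weakly to zero. Indeed, regard $\hat\eta_j$ as a function on $B$, homogeneous of degree zero. It is bounded in $L^2(B)$, and it is the gradient of $(\|\cdot\|_{K_j}-\|\cdot\|_B)/\sqrt{\Lambda_j}$, whose norm in $L^1(B)$ is $O(\sqrt{\Lambda_j})$. The argument for $\hat\xi_j$ is the same.

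Set $a_j=\ip U{\xi_j}/\Lambda_j$, $b_j=\ip{\eta_j}V/\Lambda_j$ and $r_j=\ip{\hat\xi_j}{\hat\eta_j}$. Lemma~\ref{lem:limit} gives $\E r_j\to0$, and Lemma~\ref{lem:santalo} gives $|K_j||K_j^\circ|\le|B||B^\circ|+o(\Lambda_j)$. By Lemma~\ref{lem:main},
$$
\|a_j+b_j+r_j\|_1=\Lambda_j^{-1}\,\E\big(1-\ip{x_j}{y_j}\big)\longrightarrow0.
$$
By Lemma~\ref{lem:limit} and (C), along a subsequence $b_j\to\ip U{AV}$ and $a_j\to-\ip U{AV}$ in $L^1$, with $A$ affine. Since $\|a_j\|_1+\|b_j\|_1=1$, the limit is not zero. Taking $\E_X$ and using (\ref{eq:cond}), we obtain
\begin{equation}\label{eq:expansion}
\Lambda_j^{-1}\big(\|X\|_{K_j}-1\big)\longrightarrow\ip U{AX}\quad\text{in }L^1.
\end{equation}

This limit is not zero either. Otherwise $\ip{\nu_B(z)}{Az}=0$ at every $z\in\partial B$ where $\nu_B$ is defined, because $\nu_B$ is continuous on its domain. Almost surely, all points of the relative interior of $F_U$ have the same supporting hyperplanes as $X$, so $\nu_B=U$ there. Then $\ip U{Az}=0$ on $F_U$, and in particular $\ip U{AV}=0$, which is false. Hence (\ref{eq:symdiff}) and (\ref{eq:expansion}) give $\liminf|K_j\triangle B|/\Lambda_j>0$.

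Let $T_j=\Id+\Lambda_jA$ and $t_j=\|X\|_{T_j^{-1}B}$. Then $t_j=1+O(\Lambda_j)$ uniformly, and $\|T_j(X/t_j)\|_B=1$ yields $t_j=\|X+\Lambda_jAX\|_B+O(\Lambda_j^2)$. By dominated convergence, (\ref{eq:expansion}) also holds with $T_j^{-1}B$ in place of $K_j$. By (\ref{eq:symdiff}), $|K_j\triangle T_j^{-1}B|=o(\Lambda_j)$, and so $|T_jK_j\triangle B|=o(\Lambda_j)$. This contradicts the choice of the position of $K_j$.

In the symmetric case we minimize over linear images. Then $b_j$ is unchanged when $(X,Y)$ is replaced by $(-X,-Y)$. So its limit is even, $A$ is linear by (C$'$), and the same contradiction follows.

For the second inequality in (\ref{eq:stab}), let $t\in[0,1]$ be least such that $B\subset(1+t)K$ and $B^\circ\subset(1+t)K^\circ$. Then $1+\delta\le(1+t)^2$. By duality we may assume that $\ip{y_0}{v_0}=1+t$ for some $y_0\in K^\circ$ and $v_0\in\ext B$. The function $\ip{y_0}\cdot$ has a maximum at $v_0$ on the compact manifold $Gv_0$. So on this orbit
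$$
\|v\|_K\ge\ip{y_0}v\ge1+t-C|v-v_0|^2,
$$
and therefore $\E(\|V\|_K-1)_+\ge ct^{1+d/2}$. The proof of Lemma~\ref{lem:orbit}, in its dual form, bounds the left side by $C\rho(K)$.
\end{proof}

\begin{remark}
Trivially $\VP(K)\le|K||K^\circ|\le\VP(B)+C\rho(K)$. So in the position given by the proposition, $\VP(K)-\VP(B)$ has exactly the order of $\rho(K)$. This applies to all the local minimizers in Theorems~\ref{th:jordan} and~\ref{th:operator}.
\end{remark}

To verify (B) we shall use the following fact. \emph{A surjective real-analytic map between connected manifolds sends absolutely continuous measures to absolutely continuous measures.} Indeed, it is a submersion somewhere by Sard's theorem, and hence almost everywhere by analyticity.

\section{Proof of Theorem \ref{th:jordan}}

Let $J=J_1\oplus\dots\oplus J_k$ be the decomposition into simple ideals, with units $e_i$ and dimensions $N_i$. Put $e=\sum e_i$ and $N=n+1$. We make the ideals orthogonal and give $J_i$ the multiple of the trace form for which $\ip{e_i}{e_i}=N_i/N$. Then $|e|=1$, the cone $J_+$ is self-dual, and $\ip{z\circ q}p=\ip z{q\circ p}$, where $\circ$ is the Jordan product. Take
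$$
S=\{z\in J_+:\ip ze=1\},\qquad B=S-e\subset e^\perp,\qquad G=\prod_i\operatorname{Aut}(J_i).
$$
Self-duality gives $B^\circ=-B$.

We use the following facts from \cite[Chapters III and IV]{FK}. The set $\ext S$ is the disjoint union of the connected manifolds $\mathcal E_i$ of suitably scaled primitive idempotents of $J_i$. For $p,q\in\ext S$ we have $\ip pq=0$ if and only if $p\circ q=0$. The identity component of $\operatorname{Aut}(J_i)$ is transitive on ordered Jordan frames, hence on $\mathcal E_i$ and on the orthogonal pairs in $\mathcal E_i$. If $J_i$ has rank $r\ge2$, the elements of $\mathcal E_i$ orthogonal to a given one are the scaled primitive idempotents of a simple algebra of rank $r-1$. Finally, a sum of two primitive idempotents has rank at most two.

The body $B$ has centroid $0$. To see this, let $Z$ have density proportional to $\exp(-\ip ze)$ on $J_+$. Then $Z/\ip Ze$ is uniform on $S$, and the $\ip Z{e_i}$ are independent Gamma variables with parameters $N_i$. So the centroid $z_0$ of $S$ satisfies $\ip{z_0}{e_i}=N_i/N$. Being fixed by $G$, it is a combination of the $e_i$, and therefore $z_0=e$.

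Write $u=e-p$ and $v=q-e$ with $p,q\in\ext S$. Then $\ip uv=1-\ip pq$, so we may identify $I$ with the set of orthogonal pairs $(p,q)$.

\begin{lemma}\label{lem:jordanAB}
If no $J_i$ is a spin factor, then {\rm(A)} and {\rm(B)} hold.
\end{lemma}

\begin{proof}
The orbits in $I$ are the nonempty sets $I\cap(\mathcal E_i\times\mathcal E_j)$. Their indicator functions are $\ip p{e_i}\ip q{e_j}$. This proves (A).

Consider two steps $p\to q\to p'$ of the walk. A step that passes to a different ideal produces a uniformly distributed point of some $\mathcal E_j$. So we need only consider the case where $p,q,p'$ lie in the same $\mathcal E_i$, and then $J_i$ has rank at least $3$. For fixed $p$, the possible pairs $(q,p')$ form a connected real-analytic manifold, on which the walk has a smooth density. The map $(q,p')\mapsto p'$ is onto $\mathcal E_i$, because $p+p'$ has rank at most two and so is orthogonal to some $q\in\mathcal E_i$. Hence the law of $p'$ is absolutely continuous.
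\end{proof}

\begin{lemma}\label{lem:jordanC}
If no $J_i$ is a spin factor, then {\rm(C)} holds.
\end{lemma}

\begin{proof}
On a fiber of $I$, being linear in $v$, affine in $v$, and linear in $q$ are the same thing, since $\ip uv=\ip eq=1$ there. The same applies to $u$ and $p$. We claim that every $h\in\HH$ is the restriction of a bilinear form in $(p,q)$ on $J\times J$.

Suppose first that $J$ is simple, of rank $r\ge3$. We use the standard argument that a principal series representation has at most one nonzero finite-dimensional subrepresentation. Let $\Gamma$ be the identity component of the group of linear automorphisms of $J_+$ of determinant one. It is semisimple and closed under adjoints. (For $J=\Sym_r$ it consists of the maps $z\mapsto gzg^T$, $g\in SL_r(\R)$.) Extend each $h\in\HH$ to the orthogonal pairs on the extreme rays of $J_+$, positively homogeneous of degree one in each variable. The action
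$$
\gamma(p,q)=\big((\gamma^*)^{-1}p,\ \gamma q\big)
$$
preserves extreme rays, orthogonality and separate linearity. By Lemmas~\ref{lem:limit} and~\ref{lem:jordanAB}, it makes $\HH$ a continuous finite-dimensional representation of $\Gamma$.

Fix a Jordan frame $c_1,\dots,c_r$. Let $P\subset\Gamma$ be the minimal parabolic subgroup of transformations that are triangular with respect to this frame (see \cite[Section VI.3]{FK}), and let $\bar N$ be the opposite unipotent group. For matrices these come from the lower triangular and the upper unitriangular groups. Elements of $P$ fix the ray of $c_r$, and their adjoints fix the ray of $c_1$. So $P$ fixes the pair of rays of $(c_1,c_r)$. The group $\Gamma$ is transitive on orthogonal pairs of extreme rays, and $\bar NP$ is dense in $\Gamma$ by the Bruhat decomposition \cite[Chapter VII]{Kn}. Hence an $\bar N$-invariant $h\in\HH$ is determined by the single value $h(c_1,c_r)$.

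By Weyl's theorem $\HH$ is a direct sum of irreducible representations. Each of them contains a nonzero $\bar N$-invariant vector, since $\bar N$ acts unipotently. So $\HH$ is irreducible. The restrictions of bilinear forms make up a nonzero invariant subspace, which must be all of $\HH$.

For general $J$, this proves the claim on each $I\cap(\mathcal E_i\times\mathcal E_i)$. For $i\ne j$ the whole product $\mathcal E_i\times\mathcal E_j$ lies in $I$. Choose a basis $(q_l)$ of $J_j$ in $\mathcal E_j$, with coordinate functions $t_l$. Then $h(p,q)=\sum_lt_l(q)h(p,q_l)$ on this product, which is bilinear. Adding the forms obtained on the blocks $J_i\times J_j$ proves the claim.

Thus $h(p,q)=\ip p{Lq}$ for a linear map $L$ of $J$. Replace $Lq$ by $Lq-(L^*e)\circ q$. This does not change $h$, since $p\circ q=0$ on $I$, and the new map takes values in $e^\perp$. Then $h=\ip u{Av}$ with $Av=-L(v+e)$.
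\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:jordan}]
If there is no spin factor, apply Proposition~\ref{prop:criterion} with Lemmas~\ref{lem:jordanAB} and~\ref{lem:jordanC}.

For the converse we use the Laplace transform formula for the volume product (see \cite[Section 2]{Kl}). Let $K\subset e^\perp$ be a convex body with $0$ in its interior, and let $\mathcal C$ be the cone over $e+K$. Its dual $\mathcal C^*$ is the cone over $e-K^\circ$, and
\begin{equation}\label{eq:laplace}
(n!)^2|K||K^\circ|=\int_{\mathcal C}\exp(-\ip ze)\,dz\int_{\mathcal C^*}\exp(-\ip ze)\,dz.
\end{equation}
Suppose that $J_1$ is a spin factor. Its cone is the cone over $e_1+D$, where $D$ is a centered Euclidean ball of dimension at least $2$. Replace $D$ by a nearby symmetric body $D'$ that is not an ellipsoid, and keep the other factors of $J_+$. This produces a body $K$ close to $B$. The integrals in (\ref{eq:laplace}) split into products, so
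$$
\frac{\VP(K)}{\VP(B)}\le\frac{|K||K^\circ|}{|B||B^\circ|}=\frac{\VP(D')}{\VP(D)}<1
$$
by the equality case of the Blaschke--Santal\'o inequality.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor}]
Put $\chi(J)=\int_{J_+}\exp(-\ip ze)\,dz$. By (\ref{eq:laplace}) and $\VP(\Delta_n)=N^N/(n!)^2$,
$$
\VP(S(J))/\VP(\Delta_n)=N^{-N}\chi(J)^2.
$$
Multiplying the scalar product of $J_i$ by $\lambda$ multiplies the integral over its cone by $\lambda^{-N_i/2}$. So this ratio equals $\prod_iN_i^{-N_i}\chi(J_i)^2$, where $\chi(J_i)$ is computed with $|e_i|=1$. The factor for $\R$ is $1$. For $\Sym_3$ the multivariate Gamma integral gives
$$
\int_{z\ge0}\exp(-\operatorname{tr}z)\prod_{i\le j}dz_{ij}=\pi^{3/2}\,\Gamma(2)\Gamma(\tfrac32)\Gamma(1)=\frac{\pi^2}2.
$$
Hence $\chi(\Sym_3)=3^3\,2^{3/2}\,\pi^2/2$, and the factor is $\pi^4/32$. For the first assertion take $J=\Sym_3^{\,k}\oplus\R^{n+1-6k}$.

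For the second, choose any set of integers $r$ with $3\le r\le n^{1/3}$, and complete the direct sum of the corresponding algebras $\Sym_r$ to dimension $n+1$ by copies of $\R$. Different sets give inequivalent bodies, because the components of $\ext S(J)$ of positive dimension have dimensions $r-1$. Small values of $n$ are covered by the first assertion.
\end{proof}

\begin{remark}
The bound $n\ge5$ cannot be lowered to $3$: it follows from \cite{CLXX} that a strict local minimizer $K\subset\R^3$ is a tetrahedron. Minimize $\VP$ over the polytopes with at most $l$ vertices in a small closed neighborhood of $K$. The minimizers $Q_l$ tend to $K$, so for large $l$ they are local minimizers among such polytopes. Place the Santal\'o point of $Q_l$ at $0$. For small $z$ we have $\VP(Q_l)\le\VP((Q_l^\circ-z)^\circ)\le|Q_l^\circ||(Q_l^\circ-z)^\circ|$, so $Q_l^\circ$ also has Santal\'o point $0$. The shadow flow argument of \cite[Sections 4 and 5]{CLXX} then compares $Q_l$ only with nearby polytopes having the same number of vertices, and shows that $Q_l$ is a tetrahedron. We do not know what happens in dimension $4$.
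\end{remark}

\section{Proof of Theorem \ref{th:operator}}

We give the matrices the trace scalar product and let $G=\prod_i\big(O(m_i)\times O(m_i)\big)$ act by left and right multiplication. The extreme points of $B$ are the tuples $v=(O_1,\dots,O_k)$ of orthogonal matrices. An extreme point $u$ of $B^\circ$ has a single nonzero block, of the form $ab^T$ with unit vectors $a,b$. If this is the $i$-th block, then $(u,v)\in I$ exactly when $O_ib=a$.

\begin{lemma}\label{lem:operatorAB}
If no $m_i$ equals $2$, then {\rm(A)} and {\rm(B)} hold.
\end{lemma}

\begin{proof}
There is one orbit in $I$ for each $i$. Its indicator function is the scalar product of the $i$-th blocks of $u$ and $v$. This proves (A).

Two steps of the walk from $v$ choose an index $i$ and a uniform unit vector $b$. They replace $O_i$ by $O_iR$, with $R$ uniform in the stabilizer of $b$, and they replace the other $O_j$ by independent uniform matrices. So it suffices to show that, for $m\ge3$, a product $R_1\cdots R_m$ of independent copies of $R$ has an absolutely continuous law on $O(m)$.

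Fix the signs of the determinants of the $R_j$. The pairs $(b_j,R_j)$ then range over a connected real-analytic manifold. Since $m\ge3$, every reflection and every product of two reflections fixes a unit vector. So the values of $R_1\cdots R_m$ include all products of $l$ reflections, for a certain $l\ge m$. These fill a component of $O(m)$, and absolute continuity follows.
\end{proof}

\begin{lemma}\label{lem:oneblock}
For $m\ne2$ the body $B_m$ satisfies {\rm(C$'$)}.
\end{lemma}

\begin{proof}
The case $m=1$ is trivial, so let $m\ge3$. We work with complex-valued functions and extend the scalar product bilinearly. Write $h(O,b)$ for the value of $h\in\HH$ at $(u,v)=(ab^T,O)$, where $a=Ob$. Linearity in $u$ means that $h(O,\cdot)$ is a quadratic form, and evenness means that $h(-O,b)=h(O,b)$.

Fix $b$ and an orthonormal basis $b_2,\dots,b_m$ of $b^\perp$. Linearity in $v$ gives a representation
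$$
h(O,b)=\phi(a)+\sum_{j=2}^m\ip{\Phi_j(a)}{Ob_j},
$$
with a continuous function $\phi$ and continuous tangent vector fields $\Phi_j$ on $S^{m-1}$. It is unique, because $O(m-1)$ affinely spans the space of $(m-1)\times(m-1)$ matrices. Hence the maps $h\mapsto\phi$ and $h\mapsto\Phi_j$ commute with the action of $O(m)$ on $O$ by left multiplication.

The even part of $\HH$ is a finite-dimensional representation of $SO(m)$ under this action, and the bilinear forms in $(u,v)$ give a subrepresentation. So we may assume that $h$ is a highest weight vector.

We recall the decomposition of functions and of tangent fields on the sphere into spherical harmonics \cite{IT}. Each of the two spaces is multiplicity free under the group generated by $SO(m)$ and $-\Id$. Let $z$ be a highest weight vector of $\C^m$, and $Z$ a highest weight vector of the space of skew-symmetric matrices (there are two choices when $m=4$). Up to scalars, the highest weight functions are $\ip za^l$, $l\ge0$. The highest weight fields are their spherical gradients and the fields $\ip za^{l-1}Za$, for $l\ge1$. Taking evenness into account, we see that $h$ has one of the forms
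\begin{enumerate}
\item[1)] $h$ is independent of $O$;
\item[2)] $h=\ip z{Ob}^{l-1}\ip{O^Tz}{w(b)}$, with $l\ge2$ even;
\item[3)] $h=\ip z{Ob}^{l-1}\ip{O^TZOb}{w(b)}$, with $l\ge1$ odd and $\ip{w(b)}b=0$.
\end{enumerate}
Here $w(b)\in\C^m$. In case 1), $h=\ip b{Db}=\ip a{ODb}$ for a constant matrix $D$, and this is bilinear in $ab^T$ and $O$.

In the other cases $w$ is a polynomial on the sphere. Indeed, write $h=\ip{F(O,b)}{w(b)}$ with the vector $F$ displayed above. Since $F(Og^{-1},gb)=gF(O,b)$ for $g\in O(m)$, Schur's lemma gives
$$
\int_{O(m)}\bar FF^T\,dO=\lambda\,bb^T+\lambda'(\Id-bb^T)
$$
with constants $\lambda,\lambda'$. Here $\lambda'>0$, and also $\lambda>0$ in case 2). This matrix sends $w(b)$ to $\int h\bar F\,dO$, which is a polynomial in $b$. So $w$ is a polynomial.

Next we note a divisibility fact. Let $\ell\ne0$ be a linear form and $P$ a polynomial, and suppose that $\ell^jP$ agrees on the sphere with a quadratic form $Q$. Then $P$ agrees there with a form of degree $2-j$, and vanishes there if $j>2$. For $P$ has parity $(-1)^j$ on the sphere, so it may be taken homogeneous, with $\ell^jP=\ip bb^tQ$ identically for some $t\ge0$. As $m\ge3$, the polynomial $\ip bb$ is irreducible over $\C$, so $\ip bb^t$ divides $P$. We apply this for each fixed $O$, with $\ell(b)=\ip z{Ob}$.

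In case 2), the vectors $O^Tz$ span $\C^m$. So either $h=0$, or $l=2$ and $w(b)=Db$ for a constant matrix $D$. Then $h=\ip za\ip z{ODb}$ is bilinear in $ab^T$ and $O$.

In case 3), the matrices $O^TZO$, $O\in O(m)$, span all skew-symmetric matrices. So either $h=0$, or $l\in\{1,3\}$ and $\omega(b)=b\wedge w(b)$ agrees on the sphere with a form of degree $3-l$, which satisfies $b\wedge\omega(b)=0$. If $l=3$, then $\omega$ is constant, and hence zero because $m\ge3$. If $l=1$, we use that the Koszul complex of polynomial forms with differential $b\wedge\cdot$ is exact in exterior degrees below $m$. This gives $\omega(b)=b\wedge Db$ for a constant matrix $D$. Since $h$ depends on $w$ only through $\omega$, we get $h=\ip{Za}{ODb}$, which is again bilinear.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{th:operator}]
Suppose that no $m_i$ equals $2$. By Proposition~\ref{prop:criterion} and Lemma~\ref{lem:operatorAB} it remains to prove (C$'$). Let $h\in\HH$ be even. On the $i$-th orbit, linearity in $v$ gives
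$$
h(u,v)=h_i(u,O_i)+\sum_{j\ne i}\ip{C_j(u)}{O_j}.
$$
Averaging over the $O_j$, $j\ne i$, shows that $h_i$ is continuous, even and separately linear. By Lemma~\ref{lem:oneblock} it is bilinear. Integrating against the entries of $O_j$ shows that each entry $f$ of $C_j$ is continuous and odd, and that $b\mapsto f(Obb^T)$ is a quadratic form for every $O\in O(m_i)$.

We claim that $f$ is linear. This is clear if $m_i=1$. Otherwise let $a(\alpha)$ and $b(\beta)$ run over two great circles, and expand $f(a(\alpha)b(\beta)^T)$ in a double Fourier series with frequencies $(s,t)$. By oddness, only odd $s$ and $t$ occur. For every $\theta$ and each sign, some $O$ maps $b(\beta)$ to $a(\theta\pm\beta)$ for all $\beta$. So only frequencies with $|t+s|\le2$ and $|t-s|\le2$ occur, that is, $|s|=|t|=1$. The circles were arbitrary, so $f(ab^T)$ is bilinear in $(a,b)$, and the claim follows.

Thus $h$ is bilinear on each orbit. Since $u$ lies in different blocks on different orbits, these forms combine to a single one, and (C$'$) holds.

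Conversely, the real linear map $\zeta\mapsto\alpha\zeta+\beta\bar\zeta$ of $\C$ has norm $|\alpha|+|\beta|$. So $B_2$ is the $\ell_1$-sum of two discs. The volume product of an $\ell_1$-sum or a Cartesian product of symmetric bodies is the product of their volume products, times a constant depending only on the dimensions. If some $m_i$ equals $2$, replacing one disc by a nearby symmetric polygon therefore decreases $\VP(B)$.
\end{proof}

\begin{remark}
The criterion also yields polytopes that are local but not global minimizers. Let $B=\{x\in[-1,1]^6:\sum x_i=0\}$, and let $G$ be generated by the coordinate permutations and $-\Id$. Let $\bar e_i$ be the projection of the $i$-th basis vector on the hyperplane $\sum x_i=0$. Then $I$ is the single orbit of pairs $(v_i\bar e_i,v)$, where $v$ is a sign vector with sum zero, so (A) and (B) hold. An even $h\in\HH$ has the form $v_i\ell_i(v)$ with $\ell_i$ linear, and linearity in $u$ forces $\sum_i\ell_i=0$. So (C$'$) holds with $A=(\ell_1,\dots,\ell_6)$. Thus $B$ is a strict local minimizer among five-dimensional symmetric bodies, although
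$$
\VP(B)=\Big(2^5\cdot\frac{11\sqrt6}{20}\Big)\Big(\frac{2^5}{5!}\cdot\frac{15}{8\sqrt6}\Big)=\frac{33}{32}\,\VP([-1,1]^5).
$$
\end{remark}

\end{document}
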